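\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Induced Representations and the Inaudibility of Characteristic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Laplace spectrum on functions does not determine the cobordism class of a closed Riemannian manifold. In every dimension $4n\geq48$ we construct isospectral simply connected manifolds with different Pontryagin numbers and different Stiefel--Whitney numbers. Apart from the rescalings of the signature and of the $\hat{A}$-genus, every genus is shown to be nonzero on some simply connected manifold which is isospectral to a boundary. We also obtain isospectral closed manifolds, with three components each, whose Euler characteristics differ. The proofs rest on the quotients by representations of Parzanchevski and Band.
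\end{abstract}

\maketitle

\section{Introduction}

Can one hear whether a manifold is a boundary? By the work of Thom and Wall this is a question about characteristic numbers, and it belongs to a line of inquiry as old as Kac's lecture \cite{Kac}, which ended by asking about the number of holes in a drum. McKean and Singer showed that the Euler characteristic of a smooth surface can be read from the spectrum of its Laplacian \cite{MS}. In higher dimensions, the heat equation proof of the index theorem expresses characteristic numbers through the spectra of Laplacians on various bundles \cite{ABP}. To our knowledge, it has remained open whether the Laplacian on functions determines them. For the wider question of which topology can be heard, see \cite{Gordon,CK}.

Two earlier developments bear directly on this problem. The first is the construction of isospectral manifolds with different fundamental groups, by Vign\'eras \cite{Vigneras} and then systematically by Sunada \cite{Sunada}; recently such pairs were found even among spherical space forms \cite{CL}. These pairs have a common finite Riemannian cover, of the same degree over both, so their Pontryagin numbers agree up to orientation. The second is the construction of simply connected examples. Those of Schueth \cite{Schueth} are metrics on one and the same manifold. Those of Sutton \cite{Sutton}, and the non-homeomorphic ones of An, Yu and Yu \cite{AYY}, are homogeneous spaces whose isotropy groups are not of maximal rank, so that their Pontryagin numbers and Euler characteristics all vanish.

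We prove that Pontryagin numbers and Stiefel--Whitney numbers cannot be heard, even among simply connected manifolds (theorem \ref{thm:48}). Neither can the property of being an oriented boundary, nor any genus other than, possibly, the signature and the $\hat A$-genus (theorem \ref{thm:genera}). For the Euler characteristic our result is partial: it cannot be heard either, but the examples are disconnected (theorem \ref{thm:euler}).

The starting point is an idea of Parzanchevski and Band \cite{PB}. A space can be divided by any representation of a group of its symmetries, and representations with isomorphic inductions give isospectral quotients. A fibre bundle is, spectrally, a sum of infinitely many such quotients, one for each eigenspace of the fibre. We find two torus actions on a projective space for which all the corresponding inductions are isomorphic. For this we borrow a device of Larsen and Pink \cite{LP}, who turn a vanishing determinant into an equality between two orbits of an alternating group.

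Section \ref{sec:genera} recalls what we need about genera. Section \ref{sec:algebra} contains the representation theory and the isospectrality theorem, and section \ref{sec:building} builds bundles to which it applies. Their characteristic numbers are computed in section \ref{sec:examples}. Section \ref{sec:euler} treats the Euler characteristic, and the last section lists what remains open.

\section{Genera}\label{sec:genera}

Manifolds are smooth and closed unless a boundary is evident, and simply connected manifolds are connected. \emph{The spectrum} of a Riemannian manifold $M$ is the function $\sigma_M$ which assigns to $\lambda$ its multiplicity as an eigenvalue of the Laplacian on functions.

We write $[M]$ for the class of an oriented manifold in the oriented cobordism ring $\Omega_*$. A \emph{genus} is a unital ring homomorphism $\varphi:\Omega_*\to\C$. Genera correspond bijectively to odd formal power series $f(x)=x+\ldots\in\C[[x]]$, by
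\[
\varphi(M)=\big\langle\varphi(TM),[M]\big\rangle,\qquad \varphi(TM)=\prod_i\frac{x_i}{f(x_i)},
\]
where $\prod_i(1+x_i^2)$ is the total Pontryagin class and $[M]$ also denotes the fundamental class \cite{HBJ}. Three examples will be needed.
\begin{itemize}
\item For $t\in\C$, the series $\tanh(\sqrt t\,x)/\sqrt t$ gives $\varphi(M^{4n})=t^n\sign(M)$.
\item The series $\sinh(\sqrt t\,x)/\sqrt t$ gives $\varphi(M^{4n})=(4t)^n\hat A(M)$.
\item The series $x+x^3$ gives the inverse of the total Pontryagin class, evaluated on $[M]$. We denote this integer by $\bar p(M)$. Pontryagin classes reduce modulo $2$ to squares of Stiefel--Whitney classes \cite{MSt}, so the parity of $\bar p(M)$ is a sum of Stiefel--Whitney numbers.
\end{itemize}
We call the genera in the first two families \emph{classical}. The case $t=0$, meaning $f=x$, is included.

Our examples are projective bundles, whose genera are given by a standard residue formula. Put $h=1/f\in\C((x))$, and let $\res$ denote the coefficient of $x^{-1}$. For a nilpotent element $e$, we define $f(x+e)$ and $h(x+e)$ by their Taylor expansions in $e$. Let $E$ be a sum of complex line bundles over an oriented manifold $X$, with first Chern classes $e_1,\ldots,e_N$, and let $\PP(E)\to X$ be the bundle of lines in $E$. Then
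\begin{equation}\label{eq:residue}
\varphi(\PP(E))=\Big\langle\varphi(TX)\cdot\res\prod_{a=1}^Nh(x+e_a),\,[X]\Big\rangle .
\end{equation}
Indeed, if $x=c_1(\mathcal O(1))$, then $H^*(\PP(E))=H^*(X)[x]/\prod_a(x+e_a)$, and integration over the fibre sends $g(x)$ to $\res\big(g(x)/\prod_a(x+e_a)\big)$. The vertical tangent bundle is stably isomorphic to $E\otimes\mathcal O(1)$, so we take $g=\prod_a(x+e_a)h(x+e_a)$.

\section{Algebra}\label{sec:algebra}

Let $G$ be a compact Lie group whose identity component $T$ is a torus. Suppose that $G$ acts by isometries on a Riemannian manifold $P$, and that $T$ acts freely. Then $P$ is a principal $T$-bundle over $B=P/T$. The orthogonal complements of the orbits form a connection, and they induce a metric on $B$. The horizontal Laplacian of $P$ commutes with $G$.

\begin{defn}
Let $K$ be $T$ or $G$, and let $R$ be a finite dimensional unitary representation of $K$. \emph{The spectrum of $P/R$}, denoted $\sigma^R$, is the spectrum of the horizontal Laplacian, acting componentwise on the $K$-equivariant maps $P\to R$.
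\end{defn}

For $K=T$ this operator is the connection Laplacian of the vector bundle $P\times_TR$ over $B$. Up to replacing $R$ by its dual, the definition is the one made in \cite{PB} for finite groups, and the next proposition is the main principle of that paper.

\begin{prop}\label{pro:frobenius}
If $R$ and $R'$ are representations of $T$ with $\Ind_T^GR\cong\Ind_T^GR'$, then $\sigma^R=\sigma^{R'}$.
\end{prop}

\begin{proof}
Realize $\Ind_T^GR$ as the space of $T$-equivariant maps $G\to R$. To a $T$-equivariant $F:P\to R$ assign the map $p\mapsto(g\mapsto F(gp))$. This is a bijection onto the $G$-equivariant maps $P\to\Ind_T^GR$, and it commutes with the horizontal Laplacian. Hence $\sigma^R=\sigma^{\Ind_T^GR}$.
\end{proof}

Now let $T$ act isometrically on a Riemannian manifold $Y$. We give $M=P\times_TY$ the \emph{connection metric}: the fibres carry the metric of $Y$, the horizontal spaces carry that of $B$, and the two are orthogonal. The following decomposition is well known \cite{BB}; Ballmann \cite{Ballmann} has also used associated bundles to obtain isospectral manifolds.

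\begin{prop}\label{pro:bundle}
Let $\Phi_\kappa\subset L^2(Y)$ be the $\kappa$-eigenspace of $Y$, regarded as a representation of $T$. Then $\sigma_M(\lambda)=\sum_\kappa\sigma^{\Phi_\kappa}(\lambda-\kappa)$.
\end{prop}

\begin{proof}
A function on $M$ is the same as a $T$-equivariant map $F:P\to L^2(Y)$. In a local trivialization the volume of $M$ is the product measure. If $F_\kappa$ denotes the component of $F$ in $\Phi_\kappa$, then the squared norm and the Dirichlet energy of the function are therefore
\[
\sum_\kappa\int_B|F_\kappa|^2\qquad\text{and}\qquad\sum_\kappa\int_B\big(|\nabla F_\kappa|^2+\kappa|F_\kappa|^2\big).
\]
So the Laplacian of $M$ is the direct sum of the connection Laplacians of the bundles $P\times_T\Phi_\kappa$, shifted by $\kappa$.
\end{proof}

We now fix the groups. Let $k\geq0$ and $T=\U(1)^{8+k}$, and name the coordinate characters of $T$
\[
w_1,\ldots,w_4,\qquad l_1,\ldots,l_4,\qquad v_1,\ldots,v_k .
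\]
The alternating group $A_4$ acts on $T$ by permuting the first four coordinates, and we put $G=T\rtimes A_4$. For a permutation $s\in S_4$, define a representation of $T$ of dimension $N=12+k$ by
\begin{equation}\label{eq:Es}
E_s=\bigoplus_{i\neq s(j)}w_il_j\ \oplus\ \bigoplus_{m=1}^kv_m .
\end{equation}
Thus $E_s$ is obtained from the $4\times4$ array $(w_il_j)$ by deleting one entry from each row and column, and adding the $v_m$. The substitution $w_i\mapsto w_{\gamma(i)}$ carries $E_s$ to $E_{\gamma s}$. We fix a transposition $\tau$ and write $E_+=E_{\mathrm{id}}$ and $E_-=E_\tau$.

Each $\PP(E_s)$ is a copy of $\CP^{N-1}$, with its Fubini--Study metric and an isometric action of $T$. Its eigenvalues are $4p(p+N-1)$ for $p\geq0$, and the corresponding eigenspace $H_p(E_s)$ consists of the harmonic polynomials of bidegree $(p,p)$ \cite{BGM}. In the representation ring of $T$,
\begin{equation}\label{eq:harmonic}
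H_p(E)=S^pE\otimes S^p\bar E-S^{p-1}E\otimes S^{p-1}\bar E ,
\end{equation}
where $S^p$ is the symmetric power and $S^{-1}=0$.

\begin{prop}\label{pro:induction}
$\Ind_T^GH_p(E_+)\cong\Ind_T^GH_p(E_-)$ for every $p\geq0$.
\end{prop}

\begin{proof}
The character of $\Ind_T^GH_p(E_s)$ vanishes outside $T$, and on $T$ it is the character of $\bigoplus_{\gamma\in A_4}H_p(E_{\gamma s})$. By \eqref{eq:harmonic}, it is enough to show that
\begin{equation}\label{eq:alternating}
\sum_{s\in S_4}\sgn(s)\,S^pE_s\otimes S^q\bar E_s=0\qquad(p,q\geq0).
\end{equation}
For a character $e$ of $T$ put $u(e)=(1-ze)(1-\zeta e^{-1})$, where $z$ and $\zeta$ are formal variables. Identifying representations with their characters, we have
\[
\sum_{p,q}z^p\zeta^q\,S^pE_s\otimes S^q\bar E_s
=\frac{\prod_ju(w_{s(j)}l_j)}{\prod_{i,j}u(w_il_j)\prod_mu(v_m)} .
\]
The denominator does not depend on $s$, and the alternating sum of the numerators is the determinant of the $4\times4$ matrix with entries
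\[
u(w_il_j)=(1+z\zeta)-z\,w_il_j-\zeta\,w_i^{-1}l_j^{-1}.
\]
This matrix is a sum of three matrices of rank one, so its determinant vanishes.
\end{proof}

\begin{thm}\label{thm:isospectral}
Let $G=T\rtimes A_4$ act isometrically on $P$, with $T$ acting freely. Then $M_+=P\times_T\PP(E_+)$ and $M_-=P\times_T\PP(E_-)$, with their connection metrics, are isospectral.
\end{thm}

\begin{proof}
By propositions \ref{pro:frobenius} and \ref{pro:induction}, $\sigma^{H_p(E_+)}=\sigma^{H_p(E_-)}$ for all $p$. The two representations belong to the same eigenvalue of the fibre, so proposition \ref{pro:bundle} applies.
\end{proof}

\begin{rem*}
Generating functions of this kind were introduced into spectral geometry by Ikeda \cite{Ikeda}, for lens spaces. Identities between sums of them also underlie the explanation, by DeFord and Doyle \cite{DD}, of the lens spaces of Lauret, Miatello and Rossetti \cite{LMR}.
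\end{rem*}

\section{Building the bundles}\label{sec:building}

To use theorem \ref{thm:isospectral} we need manifolds $P$ whose topology we control. Let $X$ be an oriented manifold with a principal $T$-bundle $Q$. Giving $Q$ amounts to giving $8+k$ complex line bundles over $X$, one for each of the characters $w_i,l_j,v_m$. We write $X_s=Q\times_T\PP(E_s)$. No symmetry is required of $X$ or $Q$. The outcome of this section is the following.

\begin{thm}\label{thm:building}
Suppose that $X$ has dimension $d\geq3$ and that its components are simply connected. Then there are isospectral, simply connected, oriented manifolds $M_+$ and $M_-$ of dimension $d+22+2k$ such that
\[
[M_+]=\sum_{s\ \mathrm{even}}[X_s],\qquad[M_-]=\sum_{s\ \mathrm{odd}}[X_s].
\]
\end{thm}

\subsection{Intuition}

If the symmetry of $P$ extended from $A_4$ to $S_4$, then $M_+$ and $M_-$ would be isometric. We therefore want a base which has the even symmetries and is otherwise arbitrary. It is obtained by attaching twelve copies of $X$ to a sphere, with the line bundles $w_i$ relabelled on each copy by a different even permutation. Over these copies $M_+$ runs through the twelve manifolds $X_s$ with $s$ even, and $M_-$ through the other twelve.

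\subsection{Method}

Two oriented manifolds with $T$-bundles can be joined by a connected sum, after trivializing the bundles over the discs used. The bundle extends over the usual cobordism between the disjoint union and the connected sum, and so do all its associated bundles. This operation therefore does not change the classes $[X_s]$, and we may assume that $X$ is simply connected.

Let $A_4$ act on $S^d\subset\mathbb R^{d+1}$ by permuting the first four coordinates. This action preserves orientation. The group $G$ acts on the trivial bundle $S^d\times T$ by $(t,\gamma)(y,t')=(\gamma y,\,t\gamma(t'))$. Choose a small closed disc $D\subset S^d$ whose twelve translates are disjoint, and let $S^\circ$ be the complement of their interiors. The boundary of $S^\circ\times T$ is the $G$-manifold $G\times_T(\partial D\times T)$.

Remove an open disc from $X$, and let $Q^\circ$ be the restriction of $Q$ to the remainder. Identify $\partial Q^\circ$ with $\partial D\times T$, as in an oriented connected sum, and extend this identification $G$-equivariantly to form
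\[
P=(S^\circ\times T)\ \cup\ (G\times_TQ^\circ).
\]
Then $G$ acts smoothly on $P$ and $T$ acts freely. We give $P$ any $G$-invariant metric, and let $M_\pm$ be the isospectral manifolds of theorem \ref{thm:isospectral}.

The base $B=P/T$ is a connected sum of twelve copies of $X$, so it is simply connected. So are $M_\pm$, which are $\CP^{11+k}$-bundles over it. The bundle $P\to B$ is the connected sum of the twelve bundles obtained from $Q$ by twisting the action of $T$ by the elements of $A_4$. Consequently
\[
[P\times_T\PP(E_s)]=\sum_{\gamma\in A_4}[X_{\gamma s}],
\]
and the cases $s=\mathrm{id}$ and $s=\tau$ prove theorem \ref{thm:building}.

\subsection{Remarks}

The invariant metric on $P$ is arbitrary, so the construction yields an infinite dimensional family of isospectral pairs. By the Leray--Hirsch theorem, $M_+$ and $M_-$ have isomorphic cohomology groups. In particular their Euler characteristics agree, and a different construction will be needed in section \ref{sec:euler}.

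\section{Examples of non-cobordant isospectral manifolds}\label{sec:examples}

The difference between the spectra of $M_+$ and $M_-$ was governed by a determinant which vanishes. The difference between their genera is governed by another determinant, which usually does not.

Choose integers $n_1,\ldots,n_k\geq0$, and put
\begin{equation}\label{eq:X}
X=Z\times Z\times\prod_{m=1}^k(\CP^1)^{n_m},\qquad Z=\CP^0\times\CP^1\times\CP^2\times\CP^3 .
\end{equation}
For $w_i$ we take the hyperplane bundle of the factor $\CP^{i-1}$ in the first copy of $Z$, and for $l_j$ that of $\CP^{j-1}$ in the second copy. For $v_m$ we take $\mathcal O(1,\ldots,1)$ on $(\CP^1)^{n_m}$, which is trivial if $n_m=0$. Denote the first Chern classes of these bundles by $\alpha_i,\beta_j,\nu_m$. The manifolds $M_\pm$ given by theorem \ref{thm:building} have dimension $46+2k+2\sum n_m$.

\begin{prop}\label{pro:wronskian}
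Let $\varphi$ be the genus of the series $f$, let $h=1/f$, and put
\[
W_f(x)=\det\left(\frac{f^{(p+q)}(x)}{p!\,q!}\right)_{0\leq p,q\leq3}.
\]
Then the pair obtained from \eqref{eq:X} satisfies
\begin{equation}\label{eq:difference}
\varphi(M_+)-\varphi(M_-)=\res\Big(W_f\,h^{16}\prod_{m=1}^kh^{(n_m)}\Big).
\end{equation}
\end{prop}

\begin{proof}
The left hand side is $\sum_s\sgn(s)\varphi(X_s)$. By \eqref{eq:residue} and \eqref{eq:Es}, this is the residue of
\begin{equation}\label{eq:integrand}
\Big\langle\varphi(TX)\,\det\big(f(x+\alpha_i+\beta_j)\big)\prod_{i,j}h(x+\alpha_i+\beta_j)\prod_mh(x+\nu_m),\,[X]\Big\rangle .
\end{equation}
Since $\alpha_i^4=\beta_j^4=0$, Taylor's formula reads
\[
f(x+\alpha_i+\beta_j)=\sum_{p,q=0}^3\alpha_i^p\,\frac{f^{(p+q)}(x)}{p!\,q!}\,\beta_j^q ,
\]
which expresses our matrix as a product of three $4\times4$ matrices. The outer two are triangular, because $\alpha_i^i=\beta_j^j=0$. Hence
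\[
\det\big(f(x+\alpha_i+\beta_j)\big)=W_f(x)\cdot\alpha_2\alpha_3^2\alpha_4^3\cdot\beta_2\beta_3^2\beta_4^3 .
\]
The monomial on the right is the orientation class of $Z\times Z$. In the other factors of \eqref{eq:integrand} we may therefore discard all classes of positive degree which come from $Z\times Z$. The product over $i,j$ becomes $h^{16}$. The class $\varphi(TX)$ becomes $1$, as $\CP^1$ is stably parallelizable. Finally, $\nu_m^{n_m}$ evaluates to $n_m!$ on $(\CP^1)^{n_m}$, so $h(x+\nu_m)$ evaluates to $h^{(n_m)}(x)$.
\end{proof}

We begin with the case $k=1$, $n_1=0$.

\begin{thm}\label{thm:48}
In every dimension $4n\geq48$ there are isospectral simply connected manifolds $M_+$ and $M_-$ for which $\bar p(M_+)-\bar p(M_-)$ is odd. They have different Pontryagin numbers, however they are oriented, and different Stiefel--Whitney numbers. In particular they are not cobordant, in either the oriented or the unoriented sense.
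\end{thm}

\begin{proof}
Take $k=1$ and $n_1=0$, so that $M_\pm$ are $\CP^{12}$-bundles over a manifold of dimension $24$, and take $f=x+x^3$. The matrix defining $W_f$ vanishes below its antidiagonal, and the antidiagonal entries are $1,3,3,1$. So $W_f=9$, and \eqref{eq:difference} gives
\[
\bar p(M_+)-\bar p(M_-)=9\res\frac1{x^{17}(1+x^2)^{17}}=9\binom{24}{8}=9\cdot735471,
\]
which is odd. For higher dimensions, multiply both manifolds by the same number of copies of $\CP^2$. This preserves isospectrality, and $\bar p(\CP^2)=-3$ is odd. The remaining assertions hold because the parity of $\bar p$ does not depend on the orientation and is a sum of Stiefel--Whitney numbers.
\end{proof}

Letting the $n_m$ vary, we reach all the other non-classical genera. We can also arrange that one of the two manifolds bounds.

\begin{thm}\label{thm:genera}
Let $\varphi$ be a genus which is not classical. Then there are isospectral simply connected manifolds $M_+$ and $M_-$ such that $M_+$ is the boundary of a compact oriented manifold, while $\varphi(M_-)\neq0$. For $\varphi=\bar p$ they exist in every dimension $4n\geq72$.
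\end{thm}

\begin{proof}
We first show that $W_f\neq0$. Up to a nonzero constant, $W_f$ is the Wronskian of $f,f',f'',f'''$. If it vanishes, then these power series are linearly dependent over $\C$. Separating odd and even parts, we find $(a,b)\neq(0,0)$ such that $af+bf''=0$ or $af'+bf'''=0$. The second equation implies the first, since an odd constant is zero. As $f\neq0$, we have $b\neq0$, so $f''=tf$ for some $t$. Then $f=\sinh(\sqrt t\,x)/\sqrt t$, and $\varphi$ is classical, contrary to assumption.

Next, let $\mathcal A\subset\C((x))$ be the unital algebra generated by $h,h',h'',\ldots$. It contains
\[
g=h'+h^2=\frac{1-f'}{f^2},
\]
which has no pole, since $f=x+O(x^3)$. If $g$ were a constant $t$, then $f'=1-tf^2$, so $f=\tanh(\sqrt t\,x)/\sqrt t$ and $\varphi$ would again be classical. Thus $g-g(0)$ is a nonzero element of $\mathcal A$ of positive order at $x=0$. Since $h$ has order $-1$, the products $(g-g(0))^ah^b$ with $a,b\geq0$ attain every integer order. So for some $\psi\in\mathcal A$ the series $W_fh^{28}\psi$ has order exactly $-1$, and hence a nonzero residue. By linearity, the residue is also nonzero for some monomial $\psi$ in $h,h',h'',\ldots$. In other words, we can choose $k\geq12$ and $n_1,\ldots,n_k$, with $n_1=\ldots=n_{12}=0$, so that the manifold $X$ in \eqref{eq:X} satisfies
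\[
\delta:=\sum_s\sgn(s)\varphi(X_s)\neq0 .
\]

The line bundles $v_1,\ldots,v_{12}$ are trivial on $X$, and we use this room to cancel $[M_+]$. For $\gamma\in A_4$, let $X^\gamma$ be $X$ with the opposite orientation and with the following line bundles. All the $w_i$ and $l_j$ are trivial. The bundles $v_1,\ldots,v_{12}$ are the twelve bundles $w_il_j$ of $X$ with $i\neq\gamma(j)$. For $m>12$, the bundle $v_m$ is that of $X$. Then for every $s$, the vector bundle associated with $E_s$ over $X^\gamma$ is isomorphic to the one associated with $E_\gamma$ over $X$. Hence $[(X^\gamma)_s]=-[X_\gamma]$ for every $s$.

Apply theorem \ref{thm:building} to the disjoint union of twelve copies of $X$ and one copy of each $X^\gamma$. We obtain an isospectral simply connected pair with
\[
[M_+]=12\sum_{s\ \mathrm{even}}[X_s]-12\sum_{\gamma\in A_4}[X_\gamma]=0,
\qquad
[M_-]=12\sum_{s\ \mathrm{odd}}[X_s]-12\sum_{\gamma\in A_4}[X_\gamma].
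\]
So $M_+$ bounds, and $\varphi(M_-)=-12\delta\neq0$.

For $f=x+x^3$ we may take $k=13$ and all $n_m=0$. The dimension is then $72$, and $\delta=9\res h^{29}=9\binom{42}{14}$. Products with copies of $\CP^2$ give the higher dimensions.
\end{proof}

\begin{rem*}
The theorem covers the top Pontryagin number $p_n$, for which $f=x/(1+x^2)$, the number $p_1^n/n!$, for which $f=xe^{-x^2}$, and all nondegenerate elliptic genera. The two exceptions are real limits of this construction. For the $\hat A$-genus the determinant in \eqref{eq:integrand} vanishes identically, and the signature is multiplicative in projective bundles.
\end{rem*}

\section{Homogeneous spaces and the Euler characteristic}\label{sec:euler}

To change the Euler characteristic we use linear relations between representations induced from subgroups of maximal rank. Give the compact symplectic group $L=\Sp(r)$ a bi-invariant metric, and give each $L/H$ the quotient metric. By Frobenius reciprocity, an irreducible representation $V$ of $L$ occurs $\dim V^H$ times in $L^2(L/H)=\Ind_H^L\mathbf 1$. The Laplacian acts on it by its Casimir eigenvalue, which does not depend on $H$. Hence $\coprod_iL/H_i$ and $\coprod_jL/H_j'$ are isospectral whenever
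\begin{equation}\label{eq:dimension}
\sum_i\dim V^{H_i}=\sum_j\dim V^{H_j'}\qquad\text{for all }V.
\end{equation}

Let $H$ be a connected closed subgroup containing the diagonal maximal torus, with Weyl group $W_H$ and half sum of positive roots $\rho$. Let $m_V(\mu)$ be the multiplicity in $V$ of the weight $\mu\in\mathbb Z^r$. Multiplying the character of $V$ by the Weyl denominator of $H$, and taking the coefficient of $e^\rho$, gives
\[
\dim V^H=\sum_{w\in W_H}\sgn(w)\,m_V(\rho-w\rho).
\]
The function $m_V$ is invariant under permutations and sign changes of the coordinates. Following \cite{LP,AYY}, we therefore introduce commuting variables $y_0,y_1,\ldots$, put $y_{-i}=y_i$, and regard $m_V$ as the linear functional $y_{\mu_1}\cdots y_{\mu_r}\mapsto m_V(\mu)$ on homogeneous polynomials of degree $r$. If $H$ is a block diagonal product of groups $\U(n)$ and $\Sp(n)$, then the formula above says that $\dim V^H$ is the value of $m_V$ on the corresponding product of the determinants
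\[
a_n=\det(y_{i-j})_{1\leq i,j\leq n}\quad\text{for }\U(n),\qquad
c_n=\det(y_{i-j}-y_{i+j})_{1\leq i,j\leq n}\quad\text{for }\Sp(n).
\]
We put $c_0=1$. The next proposition combines two identities of An, Yu and Yu \cite{AYY}. We include a proof.

\begin{prop}\label{pro:toeplitz}
For $n\geq1$ we have $2a_{2n}c_nc_{n-1}-a_{2n-1}c_n^2=a_{2n+1}c_{n-1}^2$.
\end{prop}

\begin{proof}
The matrix $A=(y_{i-j})_{-n\leq i,j\leq n}$ has determinant $a_{2n+1}$ and commutes with the flip $e_i\mapsto e_{-i}$. In the orthonormal basis consisting of $e_0$ and the vectors $e_i^\pm=(e_i\pm e_{-i})/\sqrt2$, it splits into an odd and an even block. The odd block has determinant $c_n$. Call the determinant of the even block $d_n$, so that $a_{2n+1}=c_nd_n$. Deleting $e_n^\pm$ leaves the two blocks for $n-1$. We compute the diagonal entry of $A^{-1}$ at $e_n=(e_n^++e_n^-)/\sqrt2$ by Cramer's rule in each of the two bases, and get
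\[
\frac{a_{2n}}{a_{2n+1}}=\frac12\left(\frac{c_{n-1}}{c_n}+\frac{d_{n-1}}{d_n}\right).
\]
Thus $2a_{2n}=c_{n-1}d_n+c_nd_{n-1}$. Multiplying by $c_nc_{n-1}$ gives the claim.
\end{proof}

Each of these relations involves homogeneous spaces of two different dimensions. We eliminate the terms of lower dimension between the first two relations, and find that the result is not respected by the Euler characteristic.

\begin{thm}\label{thm:euler}
In $L=\Sp(10)$ consider the block diagonal subgroups
\begin{align*}
H_1&=\U(5)\times\U(2)\times\Sp(1)^3, & H_2&=\U(3)^2\times\Sp(2)^2,\\
H_3&=\U(4)\times\U(3)\times\Sp(2)\times\Sp(1), & H_4&=\U(5)\times\U(1)\times\Sp(1)^4 .
\end{align*}
Then
\[
M=L/H_1\sqcup L/H_1\sqcup L/H_2\qquad\text{and}\qquad M'=L/H_3\sqcup L/H_3\sqcup L/H_4
\]
are isospectral manifolds, all of whose components have dimension $172$. Their Euler characteristics are $17\cdot322560$ and $16\cdot322560$.
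\end{thm}

\begin{proof}
For $n=1$ and $n=2$, proposition \ref{pro:toeplitz} reads
\[
2a_2c_1-a_1c_1^2=a_3,\qquad 2a_4c_2c_1-a_3c_2^2=a_5c_1^2 .
\]
Multiply the first identity by $a_5c_1^2$ and the second by $a_3$. The right hand sides become equal, so
\[
2a_5a_2c_1^3+a_3^2c_2^2=2a_4a_3c_2c_1+a_5a_1c_1^4 .
\]
Applying $m_V$ gives \eqref{eq:dimension} for $M$ and $M'$. The group $L$ has dimension $210$, and each $H_i$ has dimension $38$.

By the theorem of Hopf and Samelson \cite{HS}, $\chi(L/H)=|W_L|/|W_H|$ for a connected subgroup $H$ of maximal rank. Here $|W_L|=2^{10}\cdot10!=11520\cdot322560$, while $|W_{H_1}|=|W_{H_4}|=1920$ and $|W_{H_2}|=|W_{H_3}|=2304$. So $\chi(M)=(6+6+5)\cdot322560$ and $\chi(M')=(5+5+6)\cdot322560$.
\end{proof}

Although $M$ and $M'$ are disconnected, they tell us something about connected manifolds. Call a numerical function $F$ of spectra \emph{additive} if $F(\sigma+\sigma')=F(\sigma)+F(\sigma')$. Heat coefficients, residues and regular values of the zeta function, and the logarithm of the determinant are all additive.

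\begin{cor}
In every even dimension $n\geq172$, there is no additive function of the spectrum which equals the Euler characteristic on all simply connected Riemannian $n$-manifolds.
\end{cor}

\begin{proof}
The spaces $L/H_i$ are simply connected, and so are their products with copies of $S^2$. Such a function would therefore give equal Euler characteristics to the isospectral manifolds $M\times(S^2)^j$ and $M'\times(S^2)^j$, where $n=172+2j$.
\end{proof}

\section{Summary and open questions}

The spectrum of a bundle associated with $P$ is assembled from the spectra of the quotients $P/R$, and these depend only on the induced representations. The cobordism class of the bundle retains more information. For the actions \eqref{eq:Es}, the gap between the two is the gap between a determinant of rank three and the Wronskian $W_f$. As a result, the spectrum determines neither the Pontryagin numbers nor the Stiefel--Whitney numbers, nor whether a manifold is an oriented boundary.

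We have not been able to answer the following questions.
\begin{itemize}
\item Are there \emph{connected} isospectral manifolds with different Euler characteristics?
\item Does the spectrum of a connected oriented manifold determine the absolute value of its signature, or of its $\hat A$-genus? By theorem \ref{thm:genera}, these are the only candidates among genera, up to rescaling.
\item What is the least dimension in which connected isospectral manifolds can have different Pontryagin numbers for all choices of orientation? We have no reason to think that it is $48$.
\item Can a pair as in theorem \ref{thm:48} be isospectral on forms of all degrees?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AYY} J. An, J.-K. Yu and J. Yu, \emph{On the dimension datum of a subgroup and its application to isospectral manifolds}, J. Differential Geom. 94 (2013), 59--85.

\bibitem{ABP} M. Atiyah, R. Bott and V. K. Patodi, \emph{On the heat equation and the index theorem}, Invent. Math. 19 (1973), 279--330.

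\bibitem{Ballmann} W. Ballmann, \emph{On the construction of isospectral manifolds}, preprint, 2000.

\bibitem{BB} L. B\'erard-Bergery and J.-P. Bourguignon, \emph{Laplacians and Riemannian submersions with totally geodesic fibres}, Illinois J. Math. 26 (1982), 181--200.

\bibitem{BGM} M. Berger, P. Gauduchon and E. Mazet, \emph{Le spectre d'une vari\'et\'e riemannienne}, Lecture Notes in Math. 194, Springer, 1971.

\bibitem{CL} M. Colantonio and E. A. Lauret, \emph{The fundamental group of a spherical space form is not audible}, arXiv:2602.12939.

\bibitem{CK} A. Connes and M. Khalkhali, \emph{Spectral frontiers}, arXiv:2612.00194.

\bibitem{DD} D. R. DeFord and P. G. Doyle, \emph{Cyclic groups with the same Hodge series}, Rev. Un. Mat. Argentina 59 (2018), 241--254.

\bibitem{Gordon} C. S. Gordon, \emph{Survey of isospectral manifolds}, Handbook of Differential Geometry, Vol. I, North-Holland, 2000, 747--778.

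\bibitem{HBJ} F. Hirzebruch, T. Berger and R. Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.

\bibitem{HS} H. Hopf and H. Samelson, \emph{Ein Satz \"uber die Wirkungsr\"aume geschlossener Liescher Gruppen}, Comment. Math. Helv. 13 (1941), 240--251.

\bibitem{Ikeda} A. Ikeda, \emph{On lens spaces which are isospectral but not isometric}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 303--315.

\bibitem{Kac} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly 73 (1966), 1--23.

\bibitem{LP} M. Larsen and R. Pink, \emph{Determining representations from invariant dimensions}, Invent. Math. 102 (1990), 377--398.

\bibitem{LMR} E. A. Lauret, R. J. Miatello and J. P. Rossetti, \emph{Spectra of lens spaces from 1-norm spectra of congruence lattices}, Int. Math. Res. Not. (2016), 1054--1089.

\bibitem{MS} H. P. McKean and I. M. Singer, \emph{Curvature and the eigenvalues of the Laplacian}, J. Differential Geom. 1 (1967), 43--69.

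\bibitem{MSt} J. Milnor and J. Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem{PB} O. Parzanchevski and R. Band, \emph{Linear representations and isospectrality with boundary conditions}, J. Geom. Anal. 20 (2010), 439--471; arXiv:0806.1042.

\bibitem{Schueth} D. Schueth, \emph{Continuous families of isospectral metrics on simply connected manifolds}, Ann. of Math. 149 (1999), 287--308.

\bibitem{Sunada} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985), 169--186.

\bibitem{Sutton} C. J. Sutton, \emph{Isospectral simply-connected homogeneous spaces and the spectral rigidity of group actions}, Comment. Math. Helv. 77 (2002), 701--717.

\bibitem{Vigneras} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980), 21--32.

\end{thebibliography}

\end{document}
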